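\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bt}{\mathbf{t}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\capa}{Cap}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
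\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Mirror curves at strong coupling]{Uniform eigenvalue bounds and the strong coupling limit of functional-difference operators for mirror curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the operators $H=\sum_v c_vW_v$ on $L^2(\R)$, where $c_v>0$ and the $W_v$ are monomials in self-adjoint Weyl operators $U,V$ with $UV=q^2VU$, $q=\e^{\ii\pi b^2}$. This class contains the quantized mirror curves of toric Calabi--Yau threefolds of every positive genus. Using the coherent state transform we prove two-sided bounds for each eigenvalue of $H$, uniform in $b>0$ and in the coefficients. The bounds are given by an obstacle problem for the Monge--Amp\`ere equation, whose solution is the Ronkin function of the mirror curve. As $b\to\infty$ they give a Weyl law in which the logarithm of the energy is a K\"ahler parameter. We deduce, for every Newton polygon, the conifold volume conjecture and the genus zero part of the conjecture that the 't~Hooft limit of the fermionic spectral traces is the topological string free energy.
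\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Denote by $P=-\ii\,\mathrm{d}/\mathrm{d}y$ and $Q=y$ the momentum and the position on $L^2(\R)$. For $b>0$ put $X=(-bP,2\pi bQ)$ and $\hbar=2\pi b^2$, so that $[X_1,X_2]=\ii\hbar$. To each $v\in\R^2$ we attach the positive self-adjoint operator
\[
W_v=\e^{v\cdot X}.
\]
Thus $U=W_{(1,0)}$ is the shift $\psi(y)\mapsto\psi(y+\ii b)$ and $V=W_{(0,1)}$ is multiplication by $\e^{2\pi by}$. We consider the functional-difference operators
\begin{equation}\label{eq:H}
H=\sum_{v\in A}c_vW_v,\qquad c_v>0,
\end{equation}
where $A$ is a finite set whose convex hull $\Sigma$ has the origin in its interior.

For $A\subset\Z^2$ the operator $H$ quantizes the mirror curve of a toric Calabi--Yau threefold with toric diagram $\Sigma$, see \cite{ADKMV,GHM,CGM}. The basic examples are
\[
H(\zeta)=U+U^{-1}+V+\zeta V^{-1},\qquad H_{m,n}=U+V+W_{(-m,-n)}.
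\]
Their inverses are of trace class \cite{KM,LST}. Laptev, Schimmer and Takhtajan \cite{LST} proved that for fixed $b$ the number $N(\lambda)$ of their eigenvalues below $\lambda$ obeys the Weyl law
\begin{equation}\label{eq:LST}
N(\lambda)\sim\frac{|\Sigma^\circ|}{(2\pi b)^2}\log^2\lambda\qquad\text{as}\quad\lambda\to\infty.
\end{equation}
Here $\Sigma^\circ=\{x:v\cdot x\le1\text{ for all }v\in A\}$, and $|\cdot|$ denotes area. Further bounds on Riesz means are given in \cite{Ca}.

These operators were proposed in \cite{GHM,CGM} as a non-perturbative definition of the topological string. The string coupling is proportional to $1/\hbar$, so the usual topological string should appear as $b\to\infty$, the limit opposite to the semiclassical one. There are two predictions about this limit. Let $Z(N)=\tr\bigwedge^NH^{-1}$ be the fermionic spectral traces. Mari\~no and Zakany \cite{MZ}, and in higher genus Codesido, Grassi and Mari\~no \cite{CGM}, conjectured that in the 't~Hooft limit, where $b\to\infty$ with $N/b^2$ fixed, $\log Z(N)$ is asymptotic to the free energy of the topological string in the conifold frame. The conifold volume conjecture (see \cite{MZ,CGM,GM}) says that for fixed $N$ the exponential rate of decay of $Z(N)$ is given by the K\"ahler parameter at the conifold point.

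For $H_{m,n}$ and $H(\zeta)$ the kernel of $H^{-1}$ is known in terms of the quantum dilogarithm \cite{KM,KMZ}, and $Z(N)$ becomes a matrix integral. The planar limits of these integrals were computed in \cite{MZ,KMZ,Za}. The dilogarithm identities predicted for an infinite family of the operators $H_{m,n}$ were proved in \cite{DKS}. No such kernel is available for a general polygon, and we know of no published proof of either prediction in that generality, even at leading order.

In this paper we determine the spectrum of every operator \eqref{eq:H} on the logarithmic scale, uniformly in all parameters. We replace the function $\max(\log\lambda,\max_v(v\cdot x+\log c_v))$ by its least convex majorant $R$ with $\det D^2R\le4/\hbar^2$. Let $E(\nu)$ be the value of $\log\lambda$ at which the flat piece $\{R=\log\lambda\}$ has area $2\pi\hbar\nu$. Our main result, Theorem \ref{th:main}, states that
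\begin{equation}\label{eq:main}
E(j-1)-C\log j\le\log\lambda_j\le E(j+2)+C\log(j+1)+\log\#A
\end{equation}
for all $j\ge1$, with an absolute constant $C$. Theorem \ref{th:ground} evaluates $E(0)$ in terms of the Clausen function. Theorem \ref{th:mirror} identifies $E$ with a period of the mirror curve. It proves the conifold volume conjecture, and the 't~Hooft limit conjecture at genus zero, for all polygons, all real logarithmic masses and all positive 't~Hooft parameters. We do not treat the higher genus terms.

For example, for $H(\zeta)$ with $\zeta$ fixed and for $\kappa\ge4$ we obtain
\begin{equation}\label{eq:example}
\lim_{b\to\infty}\frac{N\big(\e^{b^2\mathfrak m(\kappa)}\big)}{b^2}
=\frac1{4\pi^2}\big|\{x\in\R^2:2\cosh x_1+2\cosh x_2\le\kappa\}\big|,
\end{equation}
where $\mathfrak m(\kappa)$ is the logarithmic Mahler measure of $z_1+z_1^{-1}+z_2+z_2^{-1}-\kappa$. Moreover $\log\lambda_1=4Gb^2/\pi+O(\log b)$, where $G$ is Catalan's constant. Formula \eqref{eq:example} agrees with the duality $b\leftrightarrow1/b$ discussed in \cite{HKT}.

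The proof starts from the coherent state representation of \cite{LST}, which we read as a comparison of two weighted norms on entire functions. That such comparisons are governed by subharmonic envelopes is known from complex geometry \cite{BB,Be}; see also \cite{HM}. We pass from the Laplace equation to the Monge--Amp\`ere equation by a form of the transformation of Lewy and J\"orgens \cite{Jo}, and we discretize a logarithmic potential in the manner of \cite{Yu}. The link between the Monge--Amp\`ere equation and Harnack curves is due to \cite{PR,MR,KO,KOS}. The Ronkin function was related to the genus zero free energy, through crystal melting, in \cite{OY}.

\section{The Operator $H$ with Arbitrary Exponents}\label{sec:H}

Let $A\subset\R^2\setminus\{0\}$, $\Sigma$ and $c_v$ be as in \eqref{eq:H}. The points of $A$ need not be integral. We define $H$ as the self-adjoint operator of the closed quadratic form
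\[
\fh[\psi]=\sum_{v\in A}c_v\|W_{v/2}\psi\|^2 .
\]
In Sect.~\ref{subsec:coherent} we check that this is the Friedrichs extension used in \cite{LST}, and that its spectrum consists of eigenvalues $0<\lambda_1\le\lambda_2\le\dots$ tending to infinity.

We call a convex function $R:\R^2\to\R$ \emph{admissible} if its subdifferential satisfies
\[
|\partial R(B)|\le\frac4{\hbar^2}|B|\qquad\text{for all Borel sets }B .
\]
For smooth $R$ this means $\det D^2R\le4/\hbar^2$.

\begin{proposition}\label{prop:R}
For every $\lambda\ge0$ there is a least admissible function $R_\lambda$ such that $R_\lambda\ge\log\lambda$ and $R_\lambda(x)\ge v\cdot x+\log c_v$ for all $v\in A$. The function
\[
\cN(\lambda)=\frac1{2\pi\hbar}\big|\{x:R_\lambda(x)=\log\lambda\}\big|
\]
is continuous, vanishes for $\log\lambda\le\min R_0$, is strictly increasing for $\log\lambda\ge\min R_0$, and satisfies
\begin{equation}\label{eq:Nlarge}
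\cN(\lambda)=\frac{|\Sigma^\circ|}{2\pi\hbar}\log^2\lambda+O(\log\lambda)\qquad\text{as}\quad\lambda\to\infty .
\end{equation}
Define $E(0)=\min R_0$, and define $E(\nu)$ for $\nu>0$ by $\cN(\e^{E(\nu)})=\nu$. Then for $\nu\ge0$ and $\delta>0$ in bounded sets
\begin{equation}\label{eq:modulus}
E(\nu+\delta)-E(\nu)=O\big(\delta\log(2+1/\delta)\big).
\end{equation}
\end{proposition}

The constants in \eqref{eq:Nlarge} and \eqref{eq:modulus} depend on $H$. The one in the next theorem does not.

\begin{theorem}\label{th:main}
There is an absolute constant $C$ such that \eqref{eq:main} holds for all $A$, all $c_v>0$, all $b>0$ and all $j\ge1$.
\end{theorem}

To pass to strong coupling, fix real numbers $\xi_v$ and put $c_v=\e^{b^2\xi_v}$. We write $\cE$ for the function $E$ that belongs to $b=1$.

\begin{corollary}\label{cor:strong}
Let $s_0>0$ and $t\in\R$. As $b\to\infty$,
\begin{align}
\log\lambda_j&=b^2\cE(j/b^2)+O(\log b)\quad\text{uniformly for }j\le s_0b^2,\label{eq:eig}\\
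\log\tr H^{-1}&=-b^2\cE(0)+O(\log b),\label{eq:trace}\\
\log\det\big(1+\e^{b^2t}H^{-1}\big)&=b^4\int_0^\infty\big(t-\cE(s)\big)_+\dd s+O(b^2\log b).\label{eq:det}
\end{align}
In particular, $b^{-2}N(\e^{b^2\cE(s)})\to s$ for every $s\ge0$.
\end{corollary}

\begin{remark}
For fixed $b$, Theorem \ref{th:main} and \eqref{eq:Nlarge} give the Weyl law \eqref{eq:LST} for every operator \eqref{eq:H}. Multiplying the $c_v$ by factors bounded away from $0$ and $\infty$ changes $\log\lambda_j$ by $O(1)$. Coefficients independent of $b$ therefore correspond to $\xi=0$ in Corollary \ref{cor:strong}.
\end{remark}

Proposition \ref{prop:R} is proved in Sect.~\ref{subsec:obstacle}, Theorem \ref{th:main} in Sect.~\ref{subsec:discrete}--\ref{subsec:lower}, and the corollary in Sect.~\ref{subsec:strong}.

\subsection{The Coherent State Representation}\label{subsec:coherent}
We identify $\R^2$ with $\C$ and put $\beta_v=\sqrt{\hbar/2}\,\bar v$. Integrals over subsets of $\C$ are taken with respect to area. In Bargmann's form, the coherent state transform is a unitary map $\psi\mapsto F$ onto the entire functions with
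\[
\|F\|^2=\frac1\pi\int_\C|F(z)|^2\e^{-|z|^2}<\infty ,
\]
under which $v\cdot X$ becomes $\beta_v\partial_z+\bar\beta_vz$. Hence
\begin{gather}
(W_vF)(z)=\e^{\bar\beta_vz+|\beta_v|^2/2}F(z+\beta_v),\label{eq:W}\\
\|W_{v/2}\psi\|^2=\frac1\pi\int_\C|F(z)|^2\e^{-|z-\beta_v|^2+|\beta_v|^2/2}.\label{eq:rep}
\end{gather}
Identity \eqref{eq:rep} is the representation found in \cite[Sect.~2.1 and 3.1]{LST}. Its two sides are finite simultaneously. Indeed, after a rotation of phase space $W_v$ is a multiplication operator, and \eqref{eq:rep} follows from the theorems of Plancherel and Tonelli. Formula \eqref{eq:W} defines a bijection of the space of all entire functions, and there $W_vW_{v'}$ equals $W_{v+v'}$ times a constant of modulus one.

We obtain
\begin{equation}\label{eq:form}
\fh[F]=\sum_{v\in A}\frac1\pi\int_\C|F|^2\e^{-\varphi_v},\qquad
\varphi_v(z)=|z-\beta_v|^2-\tfrac12|\beta_v|^2-\log c_v .
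\end{equation}
Since the origin is interior to $\Sigma$, the function $\sum_v\e^{|z|^2-\varphi_v}$ tends to infinity with $|z|$. So the form domain consists of all entire functions for which \eqref{eq:form} is finite, and by Montel's theorem it is compactly embedded. Thus the spectrum of $H$ is discrete and positive. The reproducing kernel of a Gaussian weight gives
\begin{equation}\label{eq:pointwise}
|F(z)|^2\le\fh[F]\,\e^{\varphi_v(z)}\qquad\text{for all }v\in A,\ z\in\C.
\end{equation}

By convexity of the exponential, the integrals \eqref{eq:rep} with $v\in\Sigma$ are bounded by a constant times $\fh[F]$. For $\frac12<r<1$ we have
\[
\int_\C|F(rz)|^2\e^{-|z-\beta_v|^2}\le r^{-2}\int_\C|F(z)|^2\e^{-|z-r\beta_v|^2},
\]
so $F(r\,\cdot)\to F$ weakly in the form domain as $r\to1$. The Taylor series of $F(r\,\cdot)$ converges in $L^2(\e^{-r^2|z|^2})$, hence in the form norm. Polynomials, which correspond to finite combinations of Hermite functions, are therefore a form core, and $H$ is the Friedrichs extension.

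Finally, every affine map of phase space with determinant one is implemented by a unitary operator. Such a map takes $H$ to another operator of the form \eqref{eq:H} with the same eigenvalues. It preserves admissibility, so it does not change $\cN$ either.

\subsection{The Obstacle Problem}\label{subsec:obstacle}
In this subsection we use the coordinate $w=\bar x/\sqrt{2\hbar}$ on phase space. Then $v\cdot x+\log c_v$ becomes $\ell_v(w)=2\re(\bar\beta_vw)+\log c_v$, admissibility reads $|\partial R(B)|\le16|B|$, and $\pi\cN(\lambda)$ is the area of $\{R_\lambda=\log\lambda\}$. We put $c_0=\lambda$ and let $v$ run over $A\cup\{0\}$, leaving out $v=0$ if $\lambda=0$.

For a convex function $R:\C\to\R$ let
\[
\widetilde R(z)=\min_w\big(R(w)+2|z-w|^2\big),\qquad u_R(z)=|z|^2-\widetilde R(z).
\]
We recall the standard properties of this regularization \cite{Mo}. It satisfies $0\le D^2\widetilde R\le4$, and every Lipschitz function with these bounds equals $\widetilde R$ for some $R$. The minimum is attained at $w(z)=z-\frac14\nabla\widetilde R(z)$, and $z\mapsto(w(z),\nabla\widetilde R(z))$ is a bijection onto the graph of $\partial R$. The Legendre transforms are related by $\widetilde R^*=R^*+\frac18|\cdot|^2$, so $R\le R'$ if and only if $u_R\ge u_{R'}$. A direct computation gives $u_{\ell_v}=\varphi_v$.

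\begin{lemma}\label{lem:lewy}
For every Borel set $S\subset\C$,
\begin{equation}\label{eq:lewy}
4\int_S\Delta u_R=16|w(S)|-|\nabla\widetilde R(S)|,
\end{equation}
provided the last term is finite. The function $R$ is admissible if and only if $u_R$ is subharmonic.
\end{lemma}

\begin{proof}
The maps $w$ and $\nabla\widetilde R$ are Lipschitz gradients of convex functions, so under each of them almost every point has at most one preimage. With $M=\frac14D^2\widetilde R$, the area formula gives $|w(S)|=\int_S\det(1-M)$ and $|\nabla\widetilde R(S)|=16\int_S\det M$. Now \eqref{eq:lewy} follows from
\[
\det(1-M)-\det M=1-\tr M=\tfrac14\Delta u_R .
\]
If $R$ is admissible, the right-hand side of \eqref{eq:lewy} is non-negative for compact $S$, because $\nabla\widetilde R(S)\subset\partial R(w(S))$. For the converse take $S=w^{-1}(B)$ with $B$ bounded.
\end{proof}

We shall use the maximum principle in the following form.

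\smallskip\noindent
(MP) \emph{Let $g$ be upper semicontinuous and bounded above on $\C$. If $g\le0$ on a non-empty closed set and $g$ is subharmonic outside it, then $g\le0$ everywhere.}

\smallskip\noindent
Indeed, for $\varepsilon>0$ the function $(g-\varepsilon)_+$ vanishes near that set. It is thus subharmonic and bounded on $\C$, hence constant.

\begin{proof}[Proof of Proposition \ref{prop:R}]
Let $\varphi=\min_v\varphi_v=|z|^2-\phi$, where $\phi=\max_v\widetilde\ell_v$ is convex and Lipschitz. Let $\phi_\rho$ be the convolution of $\phi$ with a radial mollifier of radius $\rho$. Then $\phi_\rho-\phi$ is non-negative and bounded, and it vanishes at $z$ if $\phi$ is affine on the disc $D(z,\rho)$. Moreover $\Delta\phi_\rho\le4$ for some large $\rho$ depending only on $A$ and $b$. So $\varphi$ has a largest subharmonic minorant $u$, and
\begin{equation}\label{eq:barrier}
|z|^2-\phi_\rho\le u\le\varphi .
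\end{equation}
In particular $\varphi-u$ is bounded.

For $h\in\C$ the function $\frac12(u(z+h)+u(z-h))-|h|^2$ is again a subharmonic minorant of $\varphi$, so it is at most $u$. Hence $u-|z|^2$ is concave. Together with $\Delta u\ge0$ this gives
\begin{equation}\label{eq:C11}
-2\le D^2u\le2 .
\end{equation}
The convex function $|z|^2-u$ is Lipschitz by \eqref{eq:barrier}, so $u=u_R$ for some $R$. By Lemma \ref{lem:lewy} and the maximality of $u$, this $R$ is the least admissible majorant $R_\lambda$.

Each $\varphi_v-u$ is convex and non-negative, so the contact sets $K_v=\{u=\varphi_v\}$ are closed and convex. They are disjoint, since $\nabla u=\nabla\varphi_v$ on $K_v$. Outside their union $K$ the function $u$ is harmonic, for otherwise a Poisson modification on a small disc would increase it. With \eqref{eq:C11} we get
\begin{equation}\label{eq:laplace}
\Delta u=4\cdot\mathbf 1_K\qquad\text{almost everywhere.}
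\end{equation}
We have $K_0=\{R_\lambda=\log\lambda\}$, so $|K_0|=\pi\cN(\lambda)$. The bounded convex polygon
\[
\Pi=\{z:\varphi_0(z)\le\varphi_v(z)\text{ for all }v\in A\}
\]
contains $K_0$ and meets no other $K_v$. By \eqref{eq:barrier}, $K_0$ contains every $z$ with $D(z,\rho)\subset\Pi$. This proves \eqref{eq:Nlarge}. For the same reason $K_v$ contains a disc whenever $v$ is a vertex of $\Sigma$.

Now let $\lambda'=\e^\tau\lambda$ with $\tau>0$, and mark the corresponding objects with a prime. By maximality $u-\tau\le u'\le u$. Hence $K_0\subset K_0'$, and $K_v'\subset K_v$ for $v\in A$. It also follows that $\Delta u$ depends continuously on $\lambda>0$ in the weak-$*$ topology of $L^\infty$. Since $4\pi\cN(\lambda)=\int_\Pi\Delta u$, the function $\cN$ is continuous. For $\log\lambda\le\min R_0$ we have $R_\lambda=R_0$. So $K_0$ is empty below this threshold and non-empty from the threshold on.

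Suppose that $K_0\ne\emptyset$ and that $\lambda'$ stays below a fixed bound. Choose a closed disc $D$ that lies in $K_v'$ for one vertex $v$ and all such $\lambda'$. Let $\Gamma(z,y)\sim-\log|z-y|$ be the Green function of $\C\setminus D$, extended by zero, and put $B=K_0'\setminus K_0$. By \eqref{eq:laplace}, $\Delta(u-u')\ge-4\cdot\mathbf 1_B$, and $u-u'=0$ on $D$. So (MP) gives $u-u'\le\frac2\pi\int_B\Gamma(\cdot,y)$. At a point $z\in K_0$ this reads
\[
\tau\le\frac2\pi\int_B\Gamma(z,y)\le\mathrm{const}\cdot|B|\log(2+1/|B|).
\]
This proves strict monotonicity and \eqref{eq:modulus}.
\end{proof}

\subsection{Discretizing the Contact Set}\label{subsec:discrete}
Until the end of Sect.~\ref{subsec:lower}, $C$ denotes absolute constants. Let $\nu\ge1$ be an integer and $\lambda=\e^{E(\nu)}$, so that $K_0$ is a convex set of area $\pi\nu$. By John's theorem and the affine invariance noted in Sect.~\ref{subsec:coherent}, we may assume that
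\begin{equation}\label{eq:john}
D(0,r)\subset K_0\subset\overline{D(0,2r)},\qquad\text{so that}\quad\tfrac12\sqrt\nu\le r\le\sqrt\nu .
\end{equation}
Put
\[
\Phi(z)=\frac1\pi\int_{K_0}\log|z-y|^2 ,
\]
the integral being taken in $y$. By \eqref{eq:laplace}, $u-\Phi$ is subharmonic on $\C$ and harmonic outside $\bigcup_{v\in A}K_v$.

\begin{lemma}\label{lem:points}
There are points $z_1,\dots,z_\nu\in K_0$ such that for all $z\in\C$
\[
\Big|\sum_{k=1}^\nu\log\max\big(1,|z-z_k|^2\big)-\Phi(z)\Big|\le C\log(\nu+1).
\]
\end{lemma}

\begin{proof}
Let $\mu$ be the Minkowski functional of $K_0/\sqrt\nu$. By \eqref{eq:john} it is $2$-Lipschitz and $\frac12|z|\le\mu(z)\le2|z|$. The set $\{\mu\le t\}$ has area $\pi t^2$. With $L=\lfloor\sqrt\nu\rfloor$, divide $K_0$ into the shells $\{l-1\le\mu<l\}$ for $1\le l<L$ and $\{L-1\le\mu\le\sqrt\nu\}$. The $l$-th shell has area $\pi m_l$ with an integer $m_l\ge l$. Cut it by rays from the origin into $m_l$ pieces of area $\pi$. Each piece subtends an angle at most $8\pi/l$. In this way $K_0$ is divided into sets $B_1,\dots,B_\nu$ of area $\pi$ and diameter at most $C$.

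Let $z_k\in K_0$ be the centroid of $B_k$. Then
\[
\Big|\log\max\big(1,|z-z_k|^2\big)-\frac1\pi\int_{B_k}\log|z-y|^2\Big|\le\frac C{1+|z-z_k|^2}.
\]
For bounded $|z-z_k|$ this is clear. For large $|z-z_k|$ it follows from Taylor's formula at $y=z_k$, whose linear term integrates to zero. A disc of radius $t$ contains at most $\min(\nu,(t+C)^2)$ of the points $z_k$. Summing over $k$ gives the claim.
\end{proof}

\subsection{Deriving an Upper Bound}\label{subsec:upper}
Let $\nu=j+2$ and $T(z)=\prod_{k\le j}(z-z_k)$, so that two of the points are left out. For each of those two, $\max(1,|z-z_k|^2)$ and $1+|z|^2$ differ at most by a factor $C\nu$. Lemma \ref{lem:points} therefore gives
\begin{equation}\label{eq:T}
|T|^2\e^{-\Phi}(1+|z|^2)^2
\begin{cases}
\le\nu^C&\text{on }\C,\\
\ge\nu^{-C}&\text{where }\dist(z,K_0)\ge1.
\end{cases}
\end{equation}

Consider the Hilbert space of entire functions with $\|F\|_u^2=\frac1\pi\int|F|^2\e^{-u}<\infty$. It contains all polynomials, by \eqref{eq:barrier}. So its elements divisible by $T$ form a closed subspace of codimension $j$. Let $F$ belong to the $j$-dimensional orthogonal complement.

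Choose a smooth $\chi$ with $0\le\chi\le1$ and $|\nabla\chi|\le C$, equal to $1$ where $\dist(z,K_0)\le1$ and to $0$ where $\dist(z,K_0)\ge2$. Since $u-\Phi$ is subharmonic, H\"ormander's theorem \cite[Theorem 4.4.2]{Ho} provides a solution of $\bar\partial h=F\bar\partial\chi/T$ with
\[
\int_\C\frac{|h|^2\e^{\Phi-u}}{(1+|z|^2)^2}\le\int_\C\frac{|F\bar\partial\chi|^2}{|T|^2}\,\e^{\Phi-u}.
\]
The function $F_1=\chi F-Th$ is entire. As $|z|\le C\sqrt\nu$ on $\supp\chi$, it follows from \eqref{eq:T} that
\[
\|F_1\|_u^2\le\nu^C\int_{\supp\chi}|F|^2\e^{-u}.
\]
Near $K_0$ the function $h$ is holomorphic and $\chi=1$, so $T$ divides $F_1-F$. Thus $F_1-F$ is orthogonal to $F$, and $\|F\|_u\le\|F_1\|_u$.

The function $\varphi_0-u$ vanishes on $K_0$ together with its gradient, so \eqref{eq:C11} gives $\varphi_0-u\le8$ on $\supp\chi$. Since $\e^{-\varphi_0}=\lambda\e^{-|z|^2}$ and $u\le\varphi_v$, we conclude that
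\[
\fh[F]\le\#A\,\|F\|_u^2\le\#A\,\nu^C\lambda\|F\|^2 .
\]
The min-max principle now yields the upper bound in \eqref{eq:main}.

\subsection{Deriving a Lower Bound}\label{subsec:lower}
\subsubsection{The Case $j\ge2$}
Let $\nu=j-1$ and $T(z)=\prod_{k\le\nu}(z-z_k)$. Write $\omega=C\log j$ for the bound in Lemma \ref{lem:points}. The span of the first $j$ eigenfunctions contains a function $F$ that is divisible by $T$ and has $\fh[F]=1$. It satisfies $\lambda_j\|F\|^2\ge1$.

The mean of $\log|\cdot-z_k|^2$ over the unit circle about $z$ is $\log\max(1,|z-z_k|^2)$, and the mean of $\varphi_v$ is $\varphi_v(z)+1$. Since $\log|F/T|^2$ is subharmonic, \eqref{eq:pointwise} and Lemma \ref{lem:points} give
\[
g:=\log|F/T|^2+\Phi-u-\omega-1\le\min_{v\in A}\varphi_v-u .
\]
The right-hand side equals $\varphi-u$ outside $\Pi$, so it is bounded. It vanishes on $\bigcup_{v\in A}K_v$, and outside this set $g$ is subharmonic. By (MP), $g\le0$. Since $\log|T|^2\le\Phi+\omega$, we obtain
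\[
|F|^2\le\e^{2\omega+1}\e^u\qquad\text{on }\C.
\]
Outside $\Pi$ we have $\e^{-\varphi_0}\le\sum_{v\in A}\e^{-\varphi_v}$. Therefore, with $p=\varphi_0-u$,
\begin{equation}\label{eq:lower}
\frac\lambda{\lambda_j}\le\frac1\pi\int_\C|F|^2\e^{-\varphi_0}\le1+\frac{\e^{2\omega+1}}\pi\int_\Pi\e^{-p}.
\end{equation}

To estimate the last integral, take $z\in\Pi$ with $|z|\ge6r$ and put $\theta=3r/|z|\le\frac12$. The disc $D(\theta z,r/2)$ is contained in $\theta z+(1-\theta)K_0\subset\Pi$, and on it $p\le\theta p(z)$ by convexity. By \eqref{eq:john} this disc does not meet $K_0$, so there $\Delta p=4$. As $p\ge0$, the mean of $p$ over its boundary is at least $r^2/4$. Hence
\[
p(z)\ge\frac{r|z|}{12}\ge\frac{|z|}{24},
\]
and $\int_\Pi\e^{-p}\le C\nu$. Now \eqref{eq:lower} gives $\e^{E(j-1)}\le j^C\lambda_j$.

\subsubsection{The Case $j=1$}
Here we use the uncertainty principle, and we return to the coordinate $x$. Let $\cS$ be the set of continuous convex functions $\sigma$ on $\Sigma$ with $\sigma(0)=0$ that are smooth in the interior and satisfy $\det D^2\sigma\ge\hbar^2/4$ there.

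\begin{lemma}\label{lem:S}
{\rm(i)} For every $\sigma\in\cS$ one has $E(0)\le\max_{v\in A}(\sigma(v)+\log c_v)$.

{\rm(ii)} If $\psi$ is a unit vector in the form domain, then $\sigma_\psi(v)=\log\|W_{v/2}\psi\|^2$ belongs to $\cS$.
\end{lemma}

\begin{proof}
(i) Call the maximum $M$ and put $R(x)=M+\max_{v\in\Sigma}(v\cdot x-\sigma(v))$. Apart from boundary points of $\Sigma$, the set $\partial R(B)$ equals $(\nabla\sigma)^{-1}(B)$. The map $\nabla\sigma$ is injective with Jacobian at least $\hbar^2/4$, so $R$ is admissible. It majorizes each $v\cdot x+\log c_v$. Hence $\min R_0\le\min R=M$.

(ii) By \eqref{eq:rep} and dominated convergence, $\sigma_\psi$ is continuous on $\Sigma$ and smooth in the interior. Fix an interior point $v$ and let $\psi'$ be the normalization of $W_{v/2}\psi$. For small $h$,
\[
\sigma_\psi(v+h)-\sigma_\psi(v)=\log\|\e^{h\cdot X/2}\psi'\|^2 .
\]
So $D^2\sigma_\psi(v)$ is the covariance matrix of $(X_1,X_2)$ in the state $\psi'$. It is positive, and its determinant is at least $\hbar^2/4$ by the Robertson--Schr\"odinger uncertainty relation.
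\end{proof}

For a normalized ground state $\psi$ we have $\sigma_\psi(v)+\log c_v\le\log\lambda_1$ for all $v\in A$. Thus $E(0)\le\log\lambda_1$, and Theorem \ref{th:main} is proved.

\subsection{The Strong Coupling Limit}\label{subsec:strong}
We prove Corollary \ref{cor:strong}. A function $R$ is admissible for $b=1$ if and only if $b^2R(x/b^2)$ is admissible for the value $b$. With $c_v=\e^{b^2\xi_v}$ this gives the exact scaling relation
\[
E(\nu)=b^2\cE(\nu/b^2).
\]
By \eqref{eq:modulus} applied to $\cE$, changing $\nu\le s_0b^2$ by a bounded amount changes $E(\nu)$ by $O(\log b)$. So \eqref{eq:main} implies \eqref{eq:eig}, and also
\begin{equation}\label{eq:fixedj}
\log\lambda_j=b^2\cE(0)+O(\log b)\qquad\text{for fixed }j .
\end{equation}
The limit of $b^{-2}N$ follows because $\cE$ is continuous and strictly increasing.

By \eqref{eq:Nlarge}, $\cE(s)/\sqrt s$ has a positive limit as $s\to\infty$. The lower bound in \eqref{eq:main} then gives constants $c,s_1>0$ with
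\[
\log\lambda_j\ge cb\sqrt j\qquad\text{for }j\ge s_1b^2,\ b\ge1 .
\]
Given $t$, we can therefore choose $s_0$ so large that $\sum_{j>s_0b^2}\e^{b^2t}/\lambda_j$ stays bounded. Taking $t=\cE(0)+1$ we get $1\le\lambda_1\tr H^{-1}=O(b^2)$, which proves \eqref{eq:trace}. For $j\le s_0b^2$ we have
\[
\log\big(1+\e^{b^2t}/\lambda_j\big)=b^2\big(t-\cE(j/b^2)\big)_++O(\log b).
\]
Summing over $j$ produces a Riemann sum of a monotone function, and \eqref{eq:det} follows.

\section{The Lowest Eigenvalue}\label{sec:ground}

In this section $A$ consists of points $v_1,\dots,v_r$ on the boundary of $\Sigma$, numbered counterclockwise, with coefficients $c_k=\e^{b^2\xi_k}$. Put $e_k=v_{k+1}-v_k$, where $v_{r+1}=v_1$. We call a probability vector $p=(p_1,\dots,p_r)$ \emph{balanced} if $\sum_kp_kv_k=0$. For such $p$ let $\theta_k=2\pi(p_1+\dots+p_k)$ and
\[
\cV(p)=\frac1{2\pi}\sum_{k<l}\det(e_k,e_l)\Cl_2(\theta_l-\theta_k),\qquad
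\Cl_2(\theta)=\sum_{n\ge1}\frac{\sin n\theta}{n^2}.
\]

\begin{theorem}\label{th:ground}
For every $b>0$ and every balanced $p$,
\begin{equation}\label{eq:ground}
\lambda_1\ge\e^{b^2\cV(p)}\prod_{k=1}^r\Big(\frac{c_k}{p_k}\Big)^{p_k}.
\end{equation}
As $b\to\infty$ the best of these bounds is sharp up to a power of $b$, because
\begin{equation}\label{eq:E0}
\cE(0)=\max_{p\ \mathrm{balanced}}\Big(\cV(p)+\sum_kp_k\xi_k\Big).
\end{equation}
\end{theorem}

\begin{remark}
For $H(\zeta)$ with $\zeta$ fixed, the maximum is attained at $p_k=\frac14$. Hence $\lambda_1\ge4\zeta^{1/4}\e^{4Gb^2/\pi}$ and $\cE(0)=4G/\pi$. For $H_{m,n}$ the only balanced vector is $p=(m,n,1)/(m+n+1)$. Then $\pi\cE(0)/(m+n+1)$ is the volume of the ideal hyperbolic tetrahedron with dihedral angles $\pi p_1,\pi p_2,\pi p_3$. Sums like $\cV$ also give the free energy of isoradial dimer models \cite{Ke}, and the harmonic parametrization used below is familiar in dimer theory \cite{KO,KP}.
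\end{remark}

\subsection{Deriving a Lower Bound}
By continuity we may assume that all $p_k>0$. Let $\gamma$ be the Poisson integral, on the unit disc, of the step function equal to $v_k\in\C$ on the arc $(\theta_{k-1},\theta_k)$. By the Rad\'o--Kneser--Choquet theorem for step functions and Lewy's theorem \cite[Chapters 2--4]{Du}, $\gamma$ is an orientation preserving diffeomorphism onto the interior of $\Sigma$. Since $p$ is balanced, $\gamma=g_++\overline{g_-}$ with $g_\pm$ holomorphic and $g_\pm(0)=0$. Put
\[
\Psi=\frac\hbar4\big(|g_+|^2-|g_-|^2\big),\qquad\text{so that}\quad\Delta\Psi=\hbar\det D\gamma .
\]
For $n\ne0$ the Fourier coefficients of the step function are $\gamma_n=(2\pi\ii n)^{-1}\sum_ke_k\e^{-\ii n\theta_k}$. Hence
\[
|\gamma_n|^2-|\gamma_{-n}|^2=\frac1{\pi^2n^2}\sum_{k<l}\det(e_k,e_l)\sin n(\theta_l-\theta_k),
\]
and by Parseval's identity
\begin{equation}\label{eq:mean}
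\lim_{\varrho\to1}\frac1{2\pi}\int_0^{2\pi}\Psi(\varrho\e^{\ii\theta})\dd\theta=b^2\cV(p).
\end{equation}

Let $\sigma\in\cS$. Since $\gamma$ is harmonic,
\[
\Delta(\sigma\circ\gamma)=\tr\big(D\gamma^{\mathsf T}D^2\sigma\,D\gamma\big)\ge2\sqrt{\det D^2\sigma}\,\det D\gamma\ge\Delta\Psi .
\]
So $\sigma\circ\gamma-\Psi$ is subharmonic, and it vanishes at the origin. Its circular means are non-negative, and \eqref{eq:mean} gives
\begin{equation}\label{eq:uncert}
\sum_kp_k\sigma(v_k)\ge b^2\cV(p).
\end{equation}
We apply this to $\sigma_\psi$ for a normalized ground state $\psi$. As $\lambda_1=\sum_kc_k\e^{\sigma_\psi(v_k)}$, the inequality between the weighted arithmetic and geometric means yields \eqref{eq:ground}. Letting $b\to\infty$ and using \eqref{eq:fixedj}, we obtain the inequality $\ge$ in \eqref{eq:E0}.

\subsection{Deriving an Upper Bound}
We first show that equality is attained in \eqref{eq:uncert} when all $p_k>0$. Define $\sigma$ in the interior of $\Sigma$ by
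\[
\sigma(\gamma(z))=\Psi(z)+\frac\hbar2\re\int_0^z(g_+\dd g_--g_-\dd g_+).
\]
Differentiation gives $\nabla\sigma\circ\gamma=\frac\hbar2(g_+-\overline{g_-})$. The maps $g_+\pm\overline{g_-}$ have the same Jacobian, so $\det D^2\sigma=\hbar^2/4$. The scalar product of their differentials is $|\mathrm{d}g_+|^2-|\mathrm{d}g_-|^2>0$, so $\sigma$ is convex. Extend $\sigma$ to $\Sigma$ by lower semicontinuity. The function $\sigma\circ\gamma-\Psi$ is harmonic and vanishes at the origin. Thus \eqref{eq:mean} and Fatou's lemma give $\sum_kp_k\sigma(v_k)\le b^2\cV(p)$. In particular $\sigma$ is finite on the polygon $\Sigma$, hence continuous there, and $\sigma\in\cS$.

Now let $b=1$. The set $\cS$ is convex, since $\sqrt{\det}$ is concave on positive $2\times2$ matrices. Lemma \ref{lem:S}(i) and the minimax theorem give
\[
\cE(0)\le\inf_{\sigma\in\cS}\max_p\sum_kp_k\big(\xi_k+\sigma(v_k)\big)=\max_p\inf_{\sigma\in\cS}\sum_kp_k\big(\xi_k+\sigma(v_k)\big),
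\]
where $p$ runs over all probability vectors. If $p$ is not balanced, the infimum is $-\infty$, because linear functions may be added to $\sigma$. If $p$ is balanced with positive entries, it equals $\cV(p)+\sum_kp_k\xi_k$. The infimum is concave in $p$ and $\cV$ is continuous, so the same expression is an upper bound for the remaining balanced $p$. This proves \eqref{eq:E0}.

\section{The Operators of Toric Calabi--Yau Threefolds}\label{sec:mirror}

Let $\Sigma$ be a lattice polygon with interior lattice points $\alpha_1=0,\alpha_2,\dots,\alpha_g$. Let $A$ be a set of boundary lattice points that contains the vertices, and let $c_v=\e^{b^2\xi_v}$. The $\xi_v$ are the logarithmic mass parameters. Following \cite{CGM}, put $\rho_i=(W_{\alpha_i/2}H^{-1/2})^*(W_{\alpha_i/2}H^{-1/2})$ and define the spectral determinant and the fermionic spectral traces by
\[
\Xi(\kappa)=\det\Big(1+\sum_{i=1}^g\kappa_i\rho_i\Big)=\sum_{\bN\in\Z_{\ge0}^g}Z(\bN)\,\kappa^{\bN}.
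\]
We shall see in Sect.~\ref{subsec:det} that the $\rho_i$ are of trace class.

We recall the facts about mirror curves that we need. Let $f$ be a Laurent polynomial in two variables with Newton polygon $\Sigma$. Its amoeba is the set of $x\in\R^2$ such that $f(\e^{x+\ii\theta})=0$ for some $\theta\in\R^2$. Its Ronkin function and the intercepts of that function are
\[
R_f(x)=\frac1{4\pi^2}\int_{[0,2\pi]^2}\log|f(\e^{x+\ii\theta})|\dd\theta,\qquad
t_v(f)=\inf_x\big(R_f(x)-v\cdot x\big),\quad v\in\Sigma .
\]

\smallskip\noindent
(A) (Passare and Rullg{\aa}rd \cite{PR}.) The function $R_f$ is convex, with gradient in $\Sigma$. The components of the complement of the amoeba are labelled by distinct lattice points $v\in\Sigma$, and $R_f=t_v(f)+v\cdot x$ on the component $\Omega_v$. The measure $B\mapsto|\partial R_f(B)|$ has total mass $|\Sigma|$, and on the amoeba it is at least $\pi^{-2}$ times Lebesgue measure.

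\smallskip\noindent
We put $\Omega_v=\emptyset$ if the label $v$ does not occur. A real $f$ is called \emph{Harnack} if its amoeba has the largest possible area $\pi^2|\Sigma|$; see \cite{MR} for equivalent definitions. The measure in (A) then equals $\pi^{-2}$ times Lebesgue measure on the amoeba. The intercepts at the boundary lattice points fix the positions of the tentacles of the amoeba.

\smallskip\noindent
(B) (Kenyon and Okounkov \cite{KO} for triangles, Olarte \cite{Ol} for all polygons.) The tentacle positions and the areas of the holes are global coordinates on the space of Harnack curves. That is, let $\bar\xi$ be a function on the boundary lattice points, concave along each edge. For every $\bs\in[0,\infty)^g$ there is a Harnack polynomial $f_\bs$, depending continuously on $\bs$, with $t_v(f_\bs)=\bar\xi_v$ on the boundary and $|\Omega_{\alpha_i}|=4\pi^2s_i$.

\smallskip
We take for $\bar\xi$ the least majorant of $\xi$ that is concave along each edge, and we write $t_i(\bs)=t_{\alpha_i}(f_\bs)$. The curves $f_\bs=0$ are the mirror curves with the given masses. The numbers $t_i$ are their K\"ahler parameters, that is, the normalized $A$-periods of $\log z_2\dd\log z_1$. The areas $4\pi^2s_i$ are the conjugate $B$-periods. All compact ovals shrink to nodes at $\bs=0$, which is the maximal conifold point. The genus zero free energy in the conifold frame is defined by the relations of special geometry \cite{MZ,CGM}, which in our normalization read
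\begin{equation}\label{eq:special}
\frac{\partial\cF_0}{\partial s_i}=-t_i(\bs),\qquad\cF_0(0)=0 .
\end{equation}

\begin{theorem}\label{th:mirror}
For every $\Sigma$ and $\xi$ as above the following hold.
\begin{enumerate}
\item[(i)] The function $\cE$ in Corollary \ref{cor:strong} is the K\"ahler parameter: $\cE(s)=t_1(s,0,\dots,0)$.
\item[(ii)] (Conifold volume conjecture.) For fixed $\bN$ and $b\to\infty$,
\[
\log Z(\bN)=-b^2\sum_{i=1}^gN_i\,t_i(0)+O(\log b).
\]
\item[(iii)] ('t~Hooft limit.) If $b\to\infty$ and $\bN/b^2\to\bs\in(0,\infty)^g$, then
\[
b^{-4}\log Z(\bN)\to\cF_0(\bs).
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Any interior lattice point may serve as the origin. So (i) and \eqref{eq:E0} express all K\"ahler parameters at the maximal conifold point through the Clausen function. For $H(\zeta)$ with $\zeta$ fixed, the Harnack polynomials are $z_1+z_1^{-1}+z_2+z_2^{-1}-\kappa$ with $\kappa\ge4$. Their hole is $\{2\cosh x_1+2\cosh x_2<\kappa\}$, and $t_1=\mathfrak m(\kappa)$. This gives \eqref{eq:example}.
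\end{remark}

\subsection{The Ronkin Function}
The obstacle problem of Sect.~\ref{subsec:obstacle} can now be solved explicitly.

\begin{lemma}\label{lem:ronkin}
Let $b=1$, $f=f_\bs$, and let $I\subset\{1,\dots,g\}$ contain all $i$ with $s_i>0$. Then $R_f$ is the least admissible majorant of the affine functions
\begin{equation}\label{eq:affine}
v\cdot x+\xi_v\quad(v\in A),\qquad\alpha_i\cdot x+t_i(\bs)\quad(i\in I).
\end{equation}
The set where $R_f=\alpha_i\cdot x+t_i(\bs)$ has area $4\pi^2s_i$.
\end{lemma}

\begin{proof}
Since $4/\hbar^2=\pi^{-2}$, the function $R=R_f$ is admissible. It majorizes the functions \eqref{eq:affine}. It exceeds their maximum by a bounded amount, because its gradient lies in $\Sigma$. The interior of a set on which $R$ is affine carries no Monge--Amp\`ere mass, so by (A) it meets the amoeba in a null set. This proves the last assertion.

On each non-empty $\Omega_v$ the function $R$ equals one of the functions \eqref{eq:affine}. For interior points and for vertices this is clear. Suppose that $v$ lies inside an edge. The subdifferential of $R^*$ at $v$ contains the open set $\Omega_v$, so the restriction of $R^*$ to the edge has a corner at $v$. At the lattice points of the edge we have $-R^*=\bar\xi$. Hence $\bar\xi$ is strictly concave at $v$, which forces $v\in A$ and $\bar\xi_v=\xi_v$.

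Pass to the coordinate $w$, and let $\varphi$ and $u$ be defined as in Sect.~\ref{subsec:obstacle} for the family \eqref{eq:affine}. Put $S=\{u_R<\varphi\}$. If $w(z)\in\Omega_v$, then $z=w(z)+\beta_v/2$ and $u_R(z)=\varphi_v(z)$. So $S\ne\C$, and $w(S)$ lies in the amoeba. In the coordinate $w$ this gives
\[
16|w(S)|\le16\cdot\frac{\pi^2|\Sigma|}{2\hbar}=2\hbar|\Sigma| .
\]
On the other hand, the range of $\nabla\widetilde R$ contains the interior of a copy of $\Sigma$ dilated by $\sqrt{2\hbar}$, and $\nabla\widetilde R$ takes only finitely many values outside $S$. Hence $|\nabla\widetilde R(S)|\ge2\hbar|\Sigma|$. By \eqref{eq:lewy}, the subharmonic function $u_R$ is harmonic on $S$. Since $\varphi-u_R$ is bounded, (MP) applies to $u-u_R$ and gives $u\le u_R$. The reverse inequality holds by the maximality of $u$.
\end{proof}

For $s>0$, the lemma with $\bs=(s,0,\dots,0)$ and $I=\{1\}$ gives $\cN(\e^{t_1(\bs)})=s$ at $b=1$. With $\bs=0$ and $I=\emptyset$ it gives $\min R_0=t_1(0)$. This proves part (i) of Theorem \ref{th:mirror}.

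\subsection{The Spectral Determinant}\label{subsec:det}
For $\kappa\in[0,\infty)^g$ consider the operator
\[
H_i(\kappa)=\sum_{v\in A}c_vW_{v-\alpha_i}+\sum_{l\ne i}\kappa_lW_{\alpha_l-\alpha_i},
\]
which is of the form \eqref{eq:H}. By Sect.~\ref{subsec:coherent}, $W_{\alpha_i/2}$ maps the form domain of $H$ bijectively onto that of $H_i(\kappa)$. It carries the form $\fh[\psi]+\sum_{l\ne i}\kappa_l\|W_{\alpha_l/2}\psi\|^2$ to the form of $H_i(\kappa)$, and $\|W_{\alpha_i/2}\psi\|^2$ to the square of the norm. So $(1+\sum_{l\ne i}\kappa_l\rho_l)^{-1}\rho_i$ is similar to $H_i(\kappa)^{-1}$. By \eqref{eq:main} and \eqref{eq:Nlarge} it is of trace class, and
\begin{equation}\label{eq:factor}
\Xi(\kappa)=\Xi(\kappa)\big|_{\kappa_i=0}\cdot\det\big(1+\kappa_iH_i(\kappa)^{-1}\big).
\end{equation}

The numbers $Z(\bN)$ are non-negative, being limits of mixed discriminants of positive semidefinite matrices. Hence
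\[
J_b(\bt)=b^{-4}\log\Xi\big(\e^{b^2t_1},\dots,\e^{b^2t_g}\big)
\]
is a convex function of $\bt\in\R^g$. Remove the variables one at a time by \eqref{eq:factor} and apply \eqref{eq:det} to each factor. This shows that $J_b$ converges pointwise to a convex function $J\ge0$.

Each factor is at most $\det(1+\kappa_i\rho_i)$, and $\Xi(\kappa)\ge\det(1+\kappa_i\rho_i)$. By \eqref{eq:det} and \eqref{eq:Nlarge}, $J$ therefore vanishes when all $t_i$ are sufficiently negative, and it grows faster than linearly in $\max_it_i$. Consequently
\begin{equation}\label{eq:coercive}
J(\bt)-\bs\cdot\bt\to+\infty\quad\text{as}\quad|\bt|\to\infty,\qquad\bs\in(0,\infty)^g .
\end{equation}

By \eqref{eq:factor} and \eqref{eq:det}, $\partial J/\partial t_i$ equals $\cN(\e^{t_i})$, computed for the operator $H_i$ with $b=1$ and $\kappa_l=\e^{t_l}$. Adding the linear function $\alpha_i\cdot x$ does not affect admissibility. Lemma \ref{lem:ronkin} with $I=\{1,\dots,g\}$ thus gives
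\[
\nabla J(\bt(\bs))=\bs .
\]
So $\bt(\bs)$ minimizes $J(\bt)-\bs\cdot\bt$, and $-\bt(\bs)$ is a supergradient at $\bs$ of the concave function
\[
\cF(\bs)=\inf_\bt\big(J(\bt)-\bs\cdot\bt\big).
\]
As $\bt(\bs)$ is continuous, $\nabla\cF=-\bt(\bs)$ on $(0,\infty)^g$. Moreover $\cF(0)=\inf J=0$. Being concave and upper semicontinuous, $\cF$ is continuous at $0$ along rays. Hence $\cF$ is the function $\cF_0$ of \eqref{eq:special}.

\subsection{The Fermionic Spectral Traces}
To extract the coefficients of $\Xi$ we use an inequality of Gurvits \cite{Gu,GL}. Suppose that a polynomial $\Xi=\sum Z(\bN)\kappa^\bN$ has non-negative coefficients and no zeros with all $\kappa_i$ in the open upper half-plane. Then
\begin{equation}\label{eq:gurvits}
\capa(\bN)\prod_i\frac{N_i^{N_i}\e^{-N_i}}{N_i!}\le Z(\bN)\le\capa(\bN),\qquad
\capa(\bN)=\inf_{\kappa\in(0,\infty)^g}\frac{\Xi(\kappa)}{\kappa^\bN}.
\end{equation}
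The hypotheses hold for $\det(1+\sum\kappa_i\rho_i)$ if the $\rho_i$ are positive semidefinite matrices.

The inequality extends to our $\Xi$ by finite-dimensional compression. Indeed, variables with $N_i=0$ may be put equal to zero. In the remaining variables $\log(\Xi(\kappa)/\kappa^\bN)$ is a convex function of $\log\kappa$, and it tends to infinity at infinity because each $\rho_i$ has infinite rank. If convex functions converge pointwise to such a function, their infima converge. By Stirling's formula we obtain
\begin{equation}\label{eq:Zcap}
\log Z(\bN)=\log\capa(\bN)+O\Big(\sum_i\log(N_i+2)\Big).
\end{equation}

If $\bN/b^2\to\bs\in(0,\infty)^g$, the same property of convex functions and \eqref{eq:coercive} give
\[
b^{-4}\log\capa(\bN)=\inf_\bt\big(J_b(\bt)-b^{-2}\bN\cdot\bt\big)\to\cF_0(\bs).
\]
Together with \eqref{eq:Zcap} this proves part (iii).

Finally, fix $\bN\ne0$. Let $M=\sum_iN_i$ and let $r_i$ be the $M$-th largest eigenvalue of $\rho_i$. Then $\Xi(\kappa)\ge(\kappa_ir_i)^M$ for every $i$, and so $\Xi(\kappa)\ge\prod_i(\kappa_ir_i)^{N_i}$. On the other hand, $\Xi(\kappa)\le\e^g$ at $\kappa_i=1/\tr\rho_i$. Therefore
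\[
\prod_ir_i^{N_i}\le\capa(\bN)\le\e^g\prod_i(\tr\rho_i)^{N_i}.
\]
The eigenvalues of $\rho_i$ are those of $H_i(0)^{-1}$. By \eqref{eq:fixedj}, \eqref{eq:trace} and part (i) with $\alpha_i$ as the origin, both $\log r_i$ and $\log\tr\rho_i$ equal $-b^2t_i(0)+O(\log b)$. Part (ii) now follows from \eqref{eq:Zcap}, and Theorem \ref{th:mirror} is proved.

\end{document}
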